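\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\setlist{nosep}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
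\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\alg}[1]{#1^{\mathrm{a}}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sec}{\mathrm{Sec}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ol}{\overline}

\title[The Brauer--Manin obstruction in large characteristic]{The Brauer--Manin obstruction over function fields of large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A conjecture of Colliot-Th\'el\`ene predicts that, over a global field, the rational points of a (separably) rationally connected variety are dense in its Brauer--Manin set. We prove this statement for function fields of curves over pseudo-finite fields of characteristic zero. It follows that, over a global function field whose characteristic is large compared with the degrees of the equations, the Brauer--Manin obstruction is the only obstruction to the Hasse principle, and to approximation up to a given order, on every separably rationally connected variety. In that range, smooth Fano complete intersections of dimension at least three satisfy the Hasse principle. The proof goes through a cohomological criterion for a space of sections to contain a geometrically integral variety, which solves the approximation problem over all pseudo algebraically closed fields of constants of characteristic zero.
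\end{abstract}

\maketitle

\section{Introduction}

A variety $X$ over a global field $K$ may have points in every completion of $K$ and still have no rational point. Manin observed that many such examples have a common cause: by the reciprocity law, $X(K)$ lies in the set $X(\Aa_K)^{\Br}$ of adelic points orthogonal to the Brauer group of $X$. Colliot-Th\'el\`ene \cite{CT} conjectured that $X(K)$ is dense in this set whenever $X$ is smooth, projective and rationally connected (separably so, in positive characteristic). This would imply the Hasse principle for all smooth Fano complete intersections of dimension at least three.

Over the function field of a curve $B$ over a finite field, progress has been made one class of varieties at a time. The circle method applies to forms with many variables compared with their degree \cite{Lee,BV}. By geometric methods, and away from a few small characteristics, Tian proved the Hasse principle for cubic hypersurfaces of dimension at least four and intersections of two quadrics of dimension at least three \cite{Tia17}, and showed that the Brauer--Manin obstruction to it is the only one on quartic del Pezzo surfaces \cite{Tia22}. The analogous problem for zero-cycles is governed by the integral Tate conjecture for one-cycles; see \cite{Sai,KT,Tia22} and the recent preprint \cite{TX}. A zero-cycle of degree one, however, need not give a rational point.

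A rational point of $X$ is a section of a fibration $\cX\to B$, and sections are the points of a scheme over the field of constants $k$. If that scheme contains a geometrically integral variety, then it has a point as soon as $k$ is a large enough finite field, or a pseudo algebraically closed (PAC) field in the sense of Ax \cite{Ax}. Such varieties were found by Koll\'ar and Szab\'o \cite{KS} for constant fibrations over $\Pp^1$, and by de Jong, He and Starr \cite{dJHS} when the fibres satisfy the much stronger condition of rational simple connectedness; see also \cite{Sta}.

This approach resembles the way Montenegro and Rideau-Kikuchi \cite{MRK}, following Koll\'ar \cite{Kol07} and Johnson \cite{Joh}, prove approximation theorems over pseudo $T$-closed fields. They absorb the conditions imposed by finitely many topologies into one auxiliary geometrically integral variety, so that an axiom which only provides points ends up providing density. We seek the same conclusion for the places of $k(B)$, with an auxiliary variety defined over $k$. Here we cannot always succeed, since the Brauer--Manin obstruction exists. This leaves two questions:
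\begin{itemize}
\item When does the scheme of sections with prescribed jets contain a geometrically integral variety?
\item Does the Brauer group detect this?
\end{itemize}

We answer the first question over any field of characteristic zero: this happens exactly when certain explicit extensions of finite Galois modules split (Theorem~\ref{criterion}). The point is that, once enough rational curves from a single geometrically irreducible family are attached, a component of the space of sections only remembers a homotopy class, and \'etale cohomology computes the Galois action on homotopy classes.

The answer to the second question is positive when $\Gal(k)\simeq\widehat\Zz$. This gives the full statement of the conjecture over $k(B)$, for $k$ pseudo-finite of characteristic zero (Theorem~\ref{pseudofinite}). By an ultraproduct argument, for every $N$, a separably rationally connected variety of complexity at most $N$ over a global function field of large enough characteristic has a rational point if and only if its Brauer--Manin set is non-empty. The point can be chosen of bounded height, and congruent to a given element of the Brauer--Manin set modulo a given divisor of degree at most $N$ (Theorem~\ref{global}). As far as we know, this is new already for quartic threefolds over $\Ff_q(t)$ (Corollary~\ref{Fano global}). The bound on the characteristic depends on $N$, so the conjecture over a fixed global field is not settled here.

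The comparison of components with homotopy classes is analytic. It uses the idea, due to Donaldson \cite{Don} (after Taubes) and developed by Gournay \cite{Gou}, of making a smooth map holomorphic by grafting many small rational curves onto it. Related results over $\Cc$ and $\mathbb{R}$, on approximation of sections and on one-cycles, appear in the recent preprints \cite{DGX,HW,Wu}. We have not made a detailed comparison with these or with \cite{TX}, we do not use them, and we claim no priority for the analytic statement by itself. We prove it in full because we need a version with a parameter, with jets in singular fibres and with a prescribed family of rational curves.\medskip

The text is organized as follows. Section~\ref{prelim} collects facts on models, the Brauer--Manin pairing and rational curves. In Section~\ref{combs}, we construct the family of rational curves and define stable equivalence of sections. In Section~\ref{homotopy}, we show that homotopic sections are stably equivalent. Section~\ref{PAC} contains the criterion and its consequences over PAC fields, and Section~\ref{BM} those over pseudo-finite and finite fields.

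\section{Preliminaries}\label{prelim}

We first fix notation and state the results on rational curves that will be needed.

\subsection{Models and sections}

\begin{notation}
Let $k$ be a perfect field with algebraic closure $\alg{k}$ and absolute Galois group $\Gal(k)$. A bar denotes base change to $\alg k$. Let $B$ be a smooth projective geometrically connected curve over $k$ and $K=k(B)$. For a closed point $b\in B$, we write $K_b$ for the completion and $\cO_b$ for its valuation ring. Let $X$ be a smooth projective geometrically integral $K$-variety of positive dimension, and let $X(\Aa_K)=\prod_bX(K_b)$, with the product topology.
\end{notation}

A \emph{model} of $X$ is a smooth projective $k$-variety $\cX$ with a flat morphism $f:\cX\to B$ whose generic fibre is $X$. Models exist in characteristic zero, by resolution of singularities. Points of $X(K)$ correspond to sections of $f$. A point of $X(K_b)$ extends to an $\cO_b$-point of $\cX$, along which $f$ is smooth because $\cX$ is regular. So $x\in X(\Aa_K)$ has a restriction $x|_D:D\to\cX$ to every effective divisor $D$ on $B$, and the sets $\{x' : x'|_D=x|_D\}$ form a basis of neighborhoods of $x$. We write $T_f$ for the relative tangent bundle on the smooth locus of $f$.

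\begin{definition}
A \emph{marked model} of $X$ consists of:
\begin{itemize}
\item a model $f:\cX\to B$;
\item an effective divisor $D$ with non-empty support $S$, such that $f$ is smooth over $B^\circ=B\smallsetminus S$;
\item a $B$-morphism $\xi$ from $D$ to the smooth locus of $f$.
\end{itemize}
We then set $\cX^\circ=f^{-1}(B^\circ)$ and $\Sigma=\xi(S)$, and we denote by $\Sec_\xi$ the $k$-scheme, locally of finite type, of sections $\sigma$ of $f$ with $\sigma|_D=\xi$.
\end{definition}

\subsection{The Brauer--Manin pairing}

The field $k$ is \emph{PAC} if every geometrically integral $k$-variety has a $k$-point. It is \emph{quasi-finite} if $\Gal(k)\simeq\widehat\Zz$, and \emph{pseudo-finite} if it is both. Infinite ultraproducts of finite fields are pseudo-finite \cite{Ax}.

Assume that $k$ is quasi-finite and fix a topological generator $F$ of $\Gal(k)$. Evaluating residues at $F^{\deg b}$ gives isomorphisms $\inv_b:\Br(K_b)\to\Qq/\Zz$ \cite[Chapter~XIII]{Ser}. A class $\alpha\in\Br(X)$ spreads out over a dense open subset of $B$, and $\Br(\cO_b)=0$. So the sum in the following definition is finite:
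\[X(\Aa_K)^{\Br}=\Big\{x\in X(\Aa_K) : \sum_b\inv_b\,\alpha(x_b)=0\text{ for all }\alpha\in\Br(X)\Big\}.\]
If $m$ is invertible in $k$, then $H^3(B,\mu_m)=H^1(k,\Zz/m)=\Zz/m$, and the Gysin sequence of $B^\circ\subseteq B$ is the usual exact sequence
\begin{equation}\label{reciprocity}
H^2(B^\circ,\mu_m)\xrightarrow{(\inv_s)}\bigoplus_{s\in S}\Zz/m\xrightarrow{\ \mathrm{sum}\ }\Zz/m.
\end{equation}
In characteristic zero, this shows that $X(K)\subseteq X(\Aa_K)^{\Br}$, just as over a global field.

\subsection{Rational curves}

Let $Y$ be a smooth projective geometrically integral variety of positive dimension. A morphism $\phi:\Pp^1\to Y$ is \emph{very free} if $H^1(\Pp^1,\phi^*T_Y(-2))=0$. On the scheme of very free morphisms, the maps $(\ev_0,\ev_\infty):\phi\mapsto(\phi(0),\phi(\infty))$ to $Y\times Y$ and $\phi\mapsto\phi'(0)$ to $T_Y$ are smooth. The same holds in smooth families. The variety $Y$ is \emph{separably rationally connected} if it has a very free curve over the algebraic closure. In characteristic zero, we drop the word ``separably''.

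\begin{fact}[{\cite[IV.3.9, IV.3.11, V.2.13]{Kol96} and \cite{Deb}}]\label{RC}\
\begin{enumerate}
\item If $Y$ is separably rationally connected, every geometric point of $Y$ lies on a very free curve. Moreover $Y$ is geometrically simply connected and, over $\Cc$, so is the topological space $Y(\Cc)$.
\item Separable rational connectedness is an open condition on the base of a smooth projective family.
\item Smooth Fano varieties in characteristic zero are rationally connected.
\end{enumerate}
\end{fact}

\begin{fact}[{Koll\'ar--Szab\'o \cite[Theorem~16]{KS}}]\label{KS}
Let $Y$ be rationally connected over a field $L$ of characteristic zero, and let $x,y\in Y(L)$ be distinct. Then the $L$-scheme of very free morphisms $\phi:\Pp^1\to Y$ with $\phi(0)=x$ and $\phi(\infty)=y$ has a geometrically irreducible component.
\end{fact}

\section{Combs and stable equivalence}\label{combs}

In this section, $k$ has characteristic zero and $X$ is rationally connected. We want an operation on components of the space of sections that commutes with $\Gal(k)$. It will consist in attaching a rational curve, taken from the following family.

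\begin{lemma}\label{teeth}
The $K$-scheme $H$ of very free morphisms $\Pp^1\to X$ has a connected component $R$ such that $\ev_0:R\to X$ is surjective with geometrically integral generic fibre.
\end{lemma}

\begin{proof}
By Fact~\ref{KS}, applied over $K(X\times X)$, there is a component $R_0$ of $H$ such that $(\ev_0,\ev_\infty):R_0\to X\times X$ has geometrically integral generic fibre. We now work over $\alg K$. By Fact~\ref{RC} and openness of $\ev_0$, there is a finite $\Gal(K)$-stable set of components $N_1,\ldots,N_r$ of $H$, with $r\geq2$, such that the $\ev_0(N_i)$ cover $X$.

Let $\fM$ be the stack of one-pointed genus zero stable maps to $X$ each of whose components is contracted or very free. It is open in the stack of stable maps. The pull-back of $T_X$ to such a curve is globally generated, so the evaluation map $\fM\to X$ is smooth and maps with irreducible domain are dense in each of its fibres (\emph{cf.} \cite[II.7.6]{Kol96}).

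Consider the following elements of $\fM$. The marked point is on a component contracted to some $x\in X$. To this component are attached $r$ chains, the $i$-th of which consists of a curve in $R_0$ going from $x$ to some $y_i$, followed by a curve in $N_i$ starting at $y_i$. Their parameter space $Z$ is smooth over $X$. Its fibre over a geometric generic point $x$ is the product of a configuration space of points on $\Pp^1$ and of the varieties $R_{0,x}\times_XN_i$. Each of these is smooth over $N_i$ with geometrically integral generic fibre, and is therefore irreducible. So $Z$ is irreducible and maps to one component $\fM_0$ of $\fM$. This component is defined over $K$, since $\Gal(K)$ only permutes the chains. The generic fibre of $\fM_0\to X$ is smooth and connected, and it receives a morphism from the geometrically connected generic fibre of $Z\to X$. It is thus geometrically integral.

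Let $x'\in X$, say $x'\in\ev_0(N_i)$. By smoothness of $(\ev_0,\ev_\infty)$, a general point $y_i$ is joined to $x'$ by a curve in $N_i$. Since $y_i$ is general, this curve occurs in some member of $Z$. Sliding the marked point along that member until it reaches $x'$, we stay in $\fM_0$. So $\fM_0\to X$ is surjective, and so is its restriction to maps with irreducible domain. The scheme $H$ is a torsor over the stack of such maps under the connected group $\mathrm{Aut}(\Pp^1,0)$, and we take for $R$ the inverse image of $\fM_0$.
\end{proof}

Given a model, $R$ is the generic fibre of a component of the scheme of very free morphisms from $\Pp^1$ to smooth fibres of $f$. The image of this component in $\cX$ is open and contains $X$, so it contains all but finitely many fibres. The following hypothesis therefore holds whenever $S$ is large enough.

\begin{hypothesis}\label{hyp}
Until the end of Section~\ref{homotopy}, we fix a marked model and assume:
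\begin{itemize}
\item[\textbf{(R)}] The scheme of very free morphisms from $\Pp^1$ to fibres of $\cX^\circ\to B^\circ$ has a component on which $\ev_0$ is onto $\cX^\circ$, with geometrically integral generic fibre.
\end{itemize}
We fix such a component and denote by $\cR$ its open subset where $\phi'(0)\neq0$.
\end{hypothesis}

The variety $\cR$ is geometrically integral. For every geometric point $x$ of $\cX^\circ$, the vectors $\phi'(0)$, for $\phi\in\cR$ with $\phi(0)=x$, form a non-empty open subset of $T_{f,x}$.

\begin{definition}
A \emph{comb} is a stable map to $\cX$ obtained from some $\sigma\in\Sec_\xi$, its \emph{handle}, by attaching finitely many (possibly no) \emph{teeth} $\phi_i\in\cR$, with $\phi_i(0)=\sigma(b_i)$, at distinct points $b_i\in B^\circ$. For a comb $C$, let $N_C$ be the sheaf of rational sections of $\sigma^*T_f$ that are regular except for at most a simple pole at each $b_i$, in the direction $\phi_i'(0)$. We say that $C$ is \emph{free} if $H^1(B,N_C(-D-b))=0$ for every geometric point $b$ of $B$.
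\end{definition}

In a small deformation of a comb, each tooth either persists or is absorbed in the handle. So combs form an open substack, defined over $k$, of the stack of stable maps that are sections near $S$ and restrict to $\xi$. The sheaf $N_C$ is the restriction to the handle of the normal sheaf of $C$, and the teeth do not contribute to $H^1$. The deformation theory of combs gives the following, over any algebraically closed extension of $k$.

\begin{fact}[{\emph{cf.} \cite[Section~2]{GHS} and \cite{HT}}]\label{free}\
\begin{enumerate}
\item Free combs form a smooth open substack, in which combs without teeth are dense. The deformations of a free section in $\Sec_\xi$ sweep out a dense subset of $\cX$.
\item A free comb remains free when teeth are added. Any comb can be made free by adding teeth, away from any given finite subset of $B$.
\end{enumerate}
\end{fact}

For the last assertion, one only needs the directions of available teeth to span $T_f$: by Serre duality, a suitable tooth at a general point lowers $h^1(N_C(-D-D'))$ if it is non-zero, where $D'$ is a fixed divisor of degree larger than the genus of $B$.

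By a \emph{free component}, we mean a connected (equivalently, irreducible) component of the stack of free combs over $\alg k$. These do not change under extension of algebraically closed fields.

\begin{lemma}\label{shift}
Let $W$ be a free component. All the combs obtained by adding one tooth to a member of $W$ lie in a single free component $W[1]$. For $g\in\Gal(k)$, we have $(gW)[1]=g(W[1])$.
\end{lemma}

\begin{proof}
The pairs $(C,b)$, where $C\in W$ and $b\in B^\circ$ carries no tooth, form an irreducible stack, which dominates $\cX^\circ$ by Fact~\ref{free}.(1). Its fibre product with $\cR$ over $\cX^\circ$ is smooth over it, with geometrically integral generic fibre by \textbf{(R)}. So this fibre product is irreducible. The second assertion holds because $\cR$ is defined over $k$.
\end{proof}

\begin{definition}
We write $W[n]$ for the $n$-th iterate of this operation. Free components $W$ and $W'$ are \emph{stably equivalent} if $W[n]=W'[n']$ for some $n,n'\geq0$. The \emph{stable class} of a comb is the class of a free component containing a comb obtained from it by adding teeth.
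\end{definition}

\begin{lemma}\label{stable class}
The stable class of a comb is well defined and only depends on its handle. Over $\Cc$, it is locally constant for the Euclidean topology on the stack of combs.
\end{lemma}

\begin{proof}
Given two free combs with handle $\sigma$, choose a third set of teeth, attached at other points, that makes $\sigma$ free. Adding it to each of the two combs shows that both of their components are stably equivalent to that of the third. This proves the first assertion. Since $\ev_0$ is smooth, teeth added to a comb can be made to follow any small deformation of that comb. As free components are open, the second assertion follows.
\end{proof}

\section{Homotopy classes of sections}\label{homotopy}

In this section, we also fix an embedding of $\alg k$ in $\Cc$, and we identify varieties with their complex points.

\begin{definition}
A $C^\infty$ section $u$ of $f$ is \emph{admissible} if it is holomorphic near $S$ and $u|_D=\xi$. An \emph{admissible homotopy} is a $C^\infty$ family $(u_t)_{t\in[0,1]}$ of admissible sections that are holomorphic on a common neighborhood of $S$.
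\end{definition}

\begin{notation}
Let $M=H_2(\cX^\circ,\Zz)$, a finitely generated group, and let $\rho\in M$ be the class of the curves in $\cR$. We write $B_0$ for the complement in $B$ of small open discs around the points of $S$.
\end{notation}

Let $u$ and $u'$ be admissible. Interpolating linearly in fibre coordinates near $\Sigma$, we can move $u'$ by an admissible homotopy so that it agrees with $u$ on small closed discs around $S$. Then $u'(B_0)-u(B_0)$ is a cycle in $\cX^\circ$, whose class we denote by $[u'-u]\in M$. The intersection of $\cX^\circ$ with a polydisc around a point of $\Sigma$ has the homotopy type of a circle, so this class does not depend on the choices. It is additive and invariant under admissible homotopies.

\begin{lemma}\label{topology}
Admissible sections exist. If $u$ is one of them, then $u'\mapsto[u'-u]$ is a bijection from admissible homotopy classes onto $M$. Moreover, $H_1(\cX^\circ,\Zz)$ is free.
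\end{lemma}

\begin{proof}
The map $\cX^\circ\to B^\circ$ is a $C^\infty$ fibre bundle whose fibre $Y$ is simply connected, and $B^\circ$ has the homotopy type of a graph. So $H_1(\cX^\circ,\Zz)=H_1(B^\circ,\Zz)$ and $M=H_0(B^\circ,H_2(Y))$, with local coefficients. Extend $\xi$ holomorphically to discs around $S$. By obstruction theory, this section extends over $B_0$, and the homotopy classes of extensions relative to the boundary form a torsor under $H^2(B_0,\partial B_0;\pi_2(Y))$. By the Hurewicz theorem and Poincar\'e duality, this group is $M$. It acts by inserting a sphere in a fibre, which adds the class of that sphere to $[u'-u]$. Finally, continuous sections and homotopies can be smoothed without changing them near $S$.
\end{proof}

\begin{proposition}\label{graft}
Let $(u_t)$ be an admissible homotopy. There are $y_t\in\Sec_\xi(\Cc)$, for $t\in[0,1]$, such that:
\begin{enumerate}
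\item $[y_t-u_t]\in\Zz\rho$;
\item $y_t=u_t$ whenever $u_t$ is holomorphic;
\item all the $y_t$ have the same stable class.
\end{enumerate}
\end{proposition}

As in \cite{Don,Gou}, a small rational curve grafted at a point acts on the Cauchy--Riemann equation like a point mass, and many point masses approximate $\dbar u_t$ weakly.

\begin{proof}
We start by choosing coordinates along the $u_t$. The pull-back of $T_f$ to $[0,1]\times B$ comes from a complex vector bundle $E$ on $B$. We choose this identification compatible with trivializations given by fibre coordinates near $\Sigma$, and we give $E$ a holomorphic structure for which these trivializations are holomorphic. Any system of local holomorphic fibre coordinates, translated and linearly normalized, maps a neighborhood of $u_t(z)$ in its fibre to $E_z$, with value $0$ and derivative the identity at $u_t(z)$. Average these maps by a partition of unity in $(t,z)$, using a single chart near each point of $S$, and invert. We obtain maps $e_t(z,v)$, for small $v\in E_z$, that are $C^\infty$ in $(t,z,v)$, biholomorphic in $v$ onto an open subset of $f^{-1}(z)$, holomorphic in $(z,v)$ near $S$, and such that $e_t(z,0)=u_t(z)$.

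We identify vertical tangent spaces with fibres of $E$ by means of $\partial_ve_t$. For a section $w(z)=e_t(z,v(z))$, the chain rule gives
\[\dbar w=\dbar v+A_t(z,v),\]
where $A_t$ is an $E$-valued $(0,1)$-form, $C^\infty$ in $(t,z,v)$ and holomorphic in $v$. It vanishes for $z\notin B_0$, provided the discs around $S$ are small enough. Also, $A_t(z,0)=\dbar u_t(z)$.

A local holomorphic section of $\ev_0:\cR\to\cX^\circ$, over an open set $O$, is a holomorphic map $\Phi:O\times\Pp^1\to\cX^\circ$ over $B$ with $\Phi(x,\cdot)\in\cR$ and $\Phi(x,0)=x$. For small $\tau$, the map $\Phi^\tau=\Phi(\cdot,\tau)$ is locally invertible, and we define a vertical vector field by
\[V^\tau(\Phi^\tau(x))=\partial_\tau\Phi(x,\tau).\]
The possible vectors $V^0(x)$ span $T_{f,x}$. So we can cover $[0,1]\times B_0$ by finitely many open boxes $I\times U$, with $U$ relatively compact in a coordinate chart of $B^\circ$, and choose for each box $\dim X$ maps $\Phi$ whose fields $V^0$ form a frame along $u_t(z)$, for $(t,z)$ in the closure of the box. We index all these maps as $\Phi_a$, with box $I_a\times U_a$ and coordinate $z_a$. For some $\varepsilon>0$, we get vectors $V_a^\tau(t,z,v)\in E_z$, defined for $(t,z)\in I_a\times U_a$ and $|v|,|\tau|\leq\varepsilon$, holomorphic in $(v,\tau)$ and bounded together with their first derivatives. Multiplying the dual frames by a partition of unity, we get linear forms $\ell_a(t,z,v)$ on $E_z$, holomorphic in $v$ and supported over a compact subset of $I_a\times U_a$, such that
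\begin{equation}\label{frame}
\sum_aV^0_a\,\ell_a=\mathrm{id}_{E_z}\qquad\text{for }z\in B_0.
\end{equation}
Let $Z_a\subseteq U_a$ be the projection of that compact subset.

By Serre duality and the identity theorem, there is a finite dimensional space $\Theta$ of $C^\infty$ forms supported in $B_0$ that maps onto $H^1(B,E(-D))$. The operator
\[W^{1,4}(E(-D))\oplus\Theta\to L^4(\Lambda^{0,1}\otimes E(-D)),\qquad(v,\theta)\mapsto\dbar v-\theta,\]
is onto with finite dimensional kernel. Let $G$ be a bounded $\Cc$-linear right inverse. Since $W^{1,4}$ embeds in the H\"older space $C^{1/2}$, the operator $G$ is compact as a map to $C^{1/4}(E(-D))\oplus\Theta$. Let $\mathfrak{B}$ be an open ball around $0$ in this last space, of radius $r$ small enough that $|v|<\varepsilon$ on it. For $(v,\theta)\in\mathfrak B$, define the scalar forms
\[\eta_a=\ell_a(t,z,v(z))\big(A_t(z,v(z))+\theta(z)\big)=h_a\,d\bar z_a.\]
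They are uniformly bounded and, by \eqref{frame}, $\sum_aV^0_a\eta_a=A_t(z,v)+\theta$.

We now discretize the $\eta_a$. Fix a metric on $B$ and a small $\delta>0$. Take a maximal $\delta$-separated set of points $p$, and the corresponding partition of $B$ into Voronoi cells $Q_p$. The cell $Q_p$ has diameter at most $2\delta$ and contains the open ball of radius $\delta/2$ around $p$. Let $j=(p,a)$ range over the pairs such that $Q_p$ meets $Z_a$; then $Q_p\subseteq U_a$. For some $\kappa>0$ independent of $\delta$, we can choose pairwise disjoint closed discs $\Delta_j=\{|z_a-c_j|\leq\kappa\delta\}\subseteq Q_p$. Let $\chi$ be a $C^\infty$ function equal to $0$ on $(-\infty,1/4]$ and to $1$ on $[1/2,\infty)$. Writing $d\mu_a$ for the Lebesgue measure in the coordinate $z_a$, we set
\[\lambda_j=\frac1\pi\int_{Q_p}h_a\,d\mu_a,\qquad
\tau_j=\chi\Big(\frac{|z_a-c_j|^2}{\kappa^2\delta^2}\Big)\frac{\lambda_j}{z_a-c_j}\quad\text{on }\Delta_j.\]
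Then $\lambda_j=O(\delta^2)$ and $\tau_j=O(\delta)$, uniformly in $t$ and $(v,\theta)$. The function
\[\frac{\partial\tau_j}{\partial\bar z_a}=\frac{\lambda_j}{\kappa^2\delta^2}\,\chi'\Big(\frac{|z_a-c_j|^2}{\kappa^2\delta^2}\Big),\]
extended by zero outside $\Delta_j$, is uniformly bounded and has integral $\pi\lambda_j$. Finally, let
\[\cE_t(v,\theta)=\sum_{j=(p,a)}V_a^{\tau_j}(t,z,v)\,\dbar\tau_j-\sum_aV^0_a(t,z,v)\,\eta_a,\]
where the terms with $t\notin I_a$ are zero.

\begin{claim}
If $\delta$ is small enough then, for every $t$, the map $G\circ\cE_t$ has a unique fixed point of norm at most $r/2$. This point depends continuously on $t$.
\end{claim}

\begin{proof}
The forms $\cE_t(v,\theta)$ are uniformly bounded and supported in a fixed compact subset of $B^\circ$. Let us integrate them against a fixed $C^\infty$ test form $\psi$. Replacing $V_a^{\tau_j}$ by $V_a^0$ changes the result by $O(\delta)$. For $j=(p,a)$, the bounded function $\partial\tau_j/\partial\bar z_a-h_a$ has integral zero on $Q_p$, while the pairing of $\psi$ with $V_a^0(t,z,v(z))$ varies by $O(\delta^{1/4})$ on $Q_p$. Summing over the cells, the integral is $O(\delta^{1/4})$, uniformly in $t$ and $(v,\theta)$.

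Hence, along any sequence of $(\delta,t,v,\theta)$ with $\delta\to0$, the forms $\cE_t(v,\theta)$ tend weakly to zero in $L^4$. As $G$ is compact, for $\delta$ small enough we have $\|G\cE_t\|\leq r/8$ on $\mathfrak B$, for all $t$. By construction, $G\circ\cE_t$ is holomorphic on $\mathfrak B$ and continuous in $t$. By the Cauchy estimates, it is a $1/4$-contraction of the closed ball of radius $r/2$.
\end{proof}

Fix such a $\delta$, let $(v,\theta)$ be the fixed point and let $w_t(z)=e_t(z,v(z))$. The equation $\dbar v-\theta=\cE_t(v,\theta)$ says that
\begin{equation}\label{CR}
\dbar w_t=\sum_{j=(p,a)}V_a^{\tau_j}(w_t)\,\dbar\tau_j.
\end{equation}
So $w_t$ is $C^\infty$, by elliptic regularity, and holomorphic outside the supports of the $\dbar\tau_j$. Since $v$ is a section of $E(-D)$, the section $w_t$ is admissible, and scaling $v$ shows that $[w_t-u_t]=0$.

If $j=(p,a)$ and $t\in I_a$, define a section $q_j$ over $\Delta_j$ by $w_t(z)=\Phi_a(q_j(z),\tau_j(z))$. By the chain rule, $\dbar w_t=d\Phi_a^{\tau_j}(\dbar q_j)+V_a^{\tau_j}(w_t)\,\dbar\tau_j$. So \eqref{CR} means that $q_j$ is holomorphic. Let
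\[y_t(z)=\Phi_a\Big(q_j(z),\frac{\lambda_j}{z_a-c_j}\Big)\quad\text{if }z\in\Delta_j\text{ and }\lambda_j\neq0,\]
and $y_t=w_t$ elsewhere. The two formulas agree near the boundary of $\Delta_j$, and the first is holomorphic at $c_j$ since $\Phi_a$ is defined for all $\tau\in\Pp^1$. Thus $y_t$ is a holomorphic, hence algebraic, section extending $\xi$.

If $\lambda_j\neq0$, the graphs of $\lambda_j/(z_a-c_j)$ and $\tau_j$ in $\Delta_j\times\Pp^1$ differ by the class of $\Pp^1$, as we see by intersecting them with $\tau=\infty$. So each such $j$ contributes $\rho$ to $[y_t-w_t]$, which proves (1). If $u_t$ is holomorphic, then $\cE_t(0,0)=0$, so the fixed point and all the $\lambda_j$ are zero. This proves (2). Assertion (3) is a consequence of the following claim.

\begin{claim}
The stable class of $y_t$ is locally constant in $t$.
\end{claim}

\begin{proof}
Fix $t_0$ and let $J$ be the set of $j=(p,a)$ with $t_0\in I_a$. For $t$ near $t_0$, the $q_j$ with $j\in J$ are defined, and $\lambda_j(t)=0$ for $j\notin J$. Let $\cC$ be the blow-up of $B\times\Cc^J$ along the disjoint subvarieties $\{c_j\}\times\{\lambda_j=0\}$. It is a flat projective family of nodal curves over $\Cc^J$, given above $\Delta_j$ by the equation $(z_a-c_j)\tau=\lambda_j$, with $\tau\in\Pp^1$. Define $g_t:\cC_{\lambda(t)}\to\cX$ by $\Phi_a(q_j(z),\tau)$ above $\Delta_j$, for $j\in J$, and by $w_t$ elsewhere. This is a comb with handle $y_t$, with a tooth at $c_j$ for each $j\in J$ such that $\lambda_j(t)=0$.

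The maps $g_t$ are jointly continuous in $t$ and in the point of $\cC$, and their graphs all have the same degree and arithmetic genus. If $t_n\to t$, any limit in the Hilbert scheme of a subsequence of the graphs of the $g_{t_n}$ contains the graph of $g_t$, which is reduced. Having the same Hilbert polynomial, it equals that graph. By properness of the relative Hilbert scheme, the graph of $g_t$, and hence the comb $g_t$, depends continuously on $t$. We conclude by Lemma~\ref{stable class}.
\end{proof}

This completes the proof of the proposition.
\end{proof}

\begin{corollary}\label{h-principle}\
\begin{enumerate}
\item The set $\Sec_\xi(\alg k)$ is non-empty. For every $\sigma_0$ in it and every $c\in M$, there is a $\sigma\in\Sec_\xi(\alg k)$ with $[\sigma-\sigma_0]\in c+\Zz\rho$.
\item If $\sigma,\sigma'\in\Sec_\xi(\alg k)$ and $[\sigma'-\sigma]=0$, then $\sigma$ and $\sigma'$ have the same stable class.
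\end{enumerate}
\end{corollary}

\begin{proof}
Both follow from Lemma~\ref{topology} and Proposition~\ref{graft}. For (1), use a constant homotopy, and replace the resulting complex section by a $\alg k$-point of its connected component in $\Sec_\xi$.
\end{proof}

\begin{proposition}\label{descent}
Assume that some $\sigma\in\Sec_\xi(\alg k)$ satisfies $[g\sigma-\sigma]=0$ for all $g\in\Gal(k)$. Then $\Sec_\xi$ contains a geometrically integral $k$-variety.
\end{proposition}

\begin{proof}
Let $W$ be a free component containing a comb with handle $\sigma$. Then $gW$ contains a comb with handle $g\sigma$. By Corollary~\ref{h-principle}.(2), $W[n]=(gW)[n']$ for some $n$ and $n'$. Comparing degrees with respect to an ample line bundle on $\cX$ defined over $k$, we see that $n=n'$. The orbit of $W$ is finite, so one $n$ works for all $g$. By Lemma~\ref{shift}, $W[n]$ is then fixed by $\Gal(k)$. Its members without teeth form a non-empty smooth irreducible open subscheme of $\ol{\Sec}_\xi$, which descends to $k$.
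\end{proof}

\section{Pseudo algebraically closed constants}\label{PAC}

We now express the hypothesis of Proposition~\ref{descent} in \'etale cohomology. For use over finite fields, we allow any perfect $k$ in the definitions. Let $X$ be separably rationally connected, fix a marked model, and let $m\geq1$ be invertible in $k$.

\begin{notation}
Let $\jmath:\cX^\circ\to\cX$ and $\imath:\Sigma\to\cX$ be the inclusions. Let $\cF_m$ be the restriction of $R\jmath_*\mu_m$ to $\cX\smallsetminus\Sigma$, extended by zero to $\cX$. It fits in a distinguished triangle
\begin{equation}\label{triangle}
\cF_m\to R\jmath_*\mu_m\to\imath_*\imath^*R\jmath_*\mu_m\xrightarrow{+1}.
\end{equation}
\end{notation}

\begin{lemma}\label{extension}
This triangle induces an exact sequence of finite $\Gal(k)$-modules
\begin{equation}\tag{$\mathrm{E}_m$}
0\to\Zz/m\to H^2(\ol\cX,\cF_m)\to H^2(\ol\cX{}^\circ,\mu_m)\to0.
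\end{equation}
Every $\sigma\in\Sec_\xi(\alg k)$ defines a retraction $r_\sigma:H^2(\ol\cX,\cF_m)\to\Zz/m$, and $r_{g\sigma}=g\cdot r_\sigma$ for $g\in\Gal(k)$.
\end{lemma}

\begin{proof}
Near $\Sigma$, the complement of $\cX^\circ$ is a smooth divisor. So the stalk of $R^q\jmath_*\mu_m$ at a point of $\ol\Sigma$ is $\mu_m$, $\Zz/m$ or $0$, according as $q=0$, $q=1$ or $q\geq2$. We get an exact sequence
\[H^1(\ol\cX{}^\circ,\mu_m)\to\bigoplus_{\ol S}\Zz/m\to H^2(\ol\cX,\cF_m)\to H^2(\ol\cX{}^\circ,\mu_m)\to0,\]
whose first map takes residues. By Fact~\ref{RC}.(1) and the Leray spectral sequence, $H^1(\ol\cX{}^\circ,\mu_m)=H^1(\ol B{}^\circ,\mu_m)$. The image of the first map therefore consists of the families with sum zero, which gives $(\mathrm E_m)$.

The same construction for $B$ itself identifies $H^2_c(\ol B{}^\circ,\mu_m)$ with $\Zz/m$, as $H^2(\ol B{}^\circ,\mu_m)=0$. The complex $\sigma^*\cF_m$ is the sheaf $\mu_m$ on $\ol B{}^\circ$, extended by zero, and we set $r_\sigma=\sigma^*$. It is a retraction because $\sigma$ is transverse to the fibres and hence preserves residues. The last assertion is transport of structure.
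\end{proof}

We say that $(\mathrm E_m)$ \emph{splits} if it has a $\Gal(k)$-invariant retraction. Note that $(\mathrm E_m)$ depends on $\xi$ only through $\Sigma$.

\begin{theorem}\label{criterion}
Let $k$ have characteristic zero, let $X$ be rationally connected, and fix a marked model satisfying \textbf{(R)}. The following are equivalent:
\begin{enumerate}[(i)]
\item $\Sec_\xi$ contains a geometrically integral $k$-variety;
\item for every $m\geq1$, the sequence $(\mathrm E_m)$ splits.
\end{enumerate}
\end{theorem}

\begin{proof}
The sequence $(\mathrm E_m)$ is unchanged by extension of algebraically closed fields. So (ii) holds over $k$ if and only if it holds over a given regular extension of $k$. If $Z$ is as in (i), its generic point is a section over the regular extension $k(Z)$, and this section gives an invariant retraction. Thus (i) implies (ii).

Let us assume (ii). Replacing $k$ by a countable relatively algebraically closed subfield over which everything is defined, we may embed $\alg k$ in $\Cc$. By the comparison theorem, and since $H_1(\cX^\circ,\Zz)$ is free, we have
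\[\Hom(H^2(\ol\cX{}^\circ,\mu_m),\Zz/m)=M/mM.\]
This gives an action of $\Gal(k)$ on $M/mM$. Similarly, $H^2(\ol\cX,\cF_m)$ is the singular cohomology of $\cX^\circ$ relative to its intersection with small polydiscs around $\Sigma$, and $r_\sigma$ is evaluation on the relative cycle $\sigma(B_0)$, suitably oriented. Hence
\begin{equation}\label{difference}
r_{\sigma'}-r_\sigma=[\sigma'-\sigma]\mod m.
\end{equation}

Embed $M$ in $\prod_mM/mM$. By \eqref{difference}, we have $g[\sigma'-\sigma]=[g\sigma'-g\sigma]$. The class $\rho$ is given modulo $m$ by pull-back to $H^2(\ol\Pp{}^1,\mu_m)=\Zz/m$ along any element of $\cR(\alg k)$, so it is fixed by $\Gal(k)$. By Corollary~\ref{h-principle}.(1), $M$ is generated by $\rho$ and finitely many classes $[\sigma'-\sigma]$. It follows that $\Gal(k)$ preserves $M$ and acts on it through a finite quotient.

Fix $\sigma_0\in\Sec_\xi(\alg k)$, and let $\Gamma$ be a finite quotient of $\Gal(k)$ whose kernel fixes $M$ and $\sigma_0$. Then $c_g=[g\sigma_0-\sigma_0]$ is a cocycle of $\Gamma$ with values in $M$. Let $e\geq1$ kill the torsion of $M$, let $m=e|\Gamma|$, and let $r$ be an invariant retraction of $(\mathrm E_m)$. Modulo $m$, we have $c_g=(g-1)(r_{\sigma_0}-r)$. So the class of $c$ comes from $H^1(\Gamma,mM)$. Since $eM$ is torsion free, the inclusion $mM\subseteq eM$ is isomorphic to multiplication by $|\Gamma|$ on $eM$, and it is zero on $H^1$. Therefore $c_g=(g-1)d$ for some $d\in M$.

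By Corollary~\ref{h-principle}.(1), there is a $\sigma$ with $[\sigma-\sigma_0]=-d+n\rho$, for some $n\in\Zz$. Then
\[[g\sigma-\sigma]=g(-d+n\rho)+c_g-(-d+n\rho)=0\]
for all $g$, and (i) follows from Proposition~\ref{descent}.
\end{proof}

\begin{corollary}\label{PAC approx}
Assume moreover that $k$ is PAC. Then $\xi$ extends to a section of $f$ if and only if every $(\mathrm E_m)$ splits. In particular, if some section passes through $\Sigma$, then every jet at $\Sigma$, of any order, is the jet of a section.
\end{corollary}

So, as in \cite{MRK}, density is a consequence of existence. In the following case there is no obstruction at all.

\begin{corollary}\label{Fano PAC}
Let $k$ be PAC of characteristic zero and let $X$ be a smooth Fano complete intersection of dimension at least three over $K$. Then $X(K)$ is dense in $X(\Aa_K)$.
\end{corollary}

\begin{proof}
By Fact~\ref{RC}.(3), $X$ is rationally connected. Consider a marked model with $S$ large enough that \textbf{(R)} holds and the fibres over $B^\circ$ are complete intersections. It suffices to show that $\Sec_\xi$ contains a geometrically integral variety, and for this we may pass to a countable field of definition. By the Lefschetz hyperplane theorem, the degree identifies the second homology group of each smooth fibre with $\Zz$, and hence $M$ with $\Zz$. Extend $\cO(1)$ to a line bundle on $\cX$. Conjugate sections have the same degree on it, so $[g\sigma-\sigma]=0$ for all $\sigma$ and $g$. We conclude by Corollary~\ref{h-principle}.(1) and Proposition~\ref{descent}.
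\end{proof}

\section{Pseudo-finite and finite constants}\label{BM}

Over a quasi-finite field, the Brauer group controls the sequences $(\mathrm E_m)$. The next statement is a variant, relative to $\Sigma$, of an argument of Saito \cite{Sai} for zero-cycles.

\begin{proposition}\label{BM splits}
Let $k$ be quasi-finite, $X$ separably rationally connected and $x\in X(\Aa_K)^{\Br}$. Fix a marked model with $\xi=x|_D$. Then $(\mathrm E_m)$ splits for every $m$ invertible in $k$.
\end{proposition}

\begin{proof}
Write $H=H^2(\ol\cX,\cF_m)$. As $\Zz/m$ is an injective $\Zz/m$-module, it suffices to show that $\Zz/m\to H/(F-1)H$ is injective. So let $\beta\in H$ be such that $(F-1)\beta\in\Zz/m$, and let us show that $(F-1)\beta=0$.

The image $\ol\alpha$ of $\beta$ in $H^2(\ol\cX{}^\circ,\mu_m)$ is invariant. Since $k$ has cohomological dimension one, it comes from some $\alpha\in H^2(\cX^\circ,\mu_m)$. For the same reason, the triangle \eqref{triangle} gives, over $k$, an exact sequence
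\[H^2(\cX,\cF_m)\to H^2(\cX^\circ,\mu_m)\to\bigoplus_{s\in S}H^1(k(s),\Zz/m)=\bigoplus_{s\in S}\Zz/m,\]
whose second map evaluates residues at the points of $\Sigma$. Since $x_s$ meets the fibre transversally at $\xi(s)$, this map sends $\alpha$ to $(\inv_s\,\alpha(x_s))_{s\in S}$.

For $b\notin S$, the point $x_b$ lies in $\cX^\circ(\cO_b)$, so $\inv_b\,\alpha(x_b)=0$. By the hypothesis on $x$, we get $\sum_{s\in S}\inv_s\,\alpha(x_s)=0$. By \eqref{reciprocity}, some $\gamma\in H^2(B^\circ,\mu_m)$ has the same invariants at $S$. Then $\alpha-f^*\gamma$ lifts to $H^2(\cX,\cF_m)$. The image $\beta'\in H$ of such a lift is invariant, and it maps to $\ol\alpha$ because $H^2(\ol B{}^\circ,\mu_m)=0$. So $\beta-\beta'\in\Zz/m$, and $\beta$ is invariant too.
\end{proof}

\begin{theorem}\label{pseudofinite}
Let $K$ be the function field of a curve over a pseudo-finite field of characteristic zero, and let $X$ be a smooth projective rationally connected variety over $K$. Then $X(K)$ is dense in $X(\Aa_K)^{\Br}$.
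\end{theorem}

\begin{proof}
Fix a model, an $x\in X(\Aa_K)^{\Br}$ and an effective divisor $D$. Enlarging $D$, we may assume that $\xi=x|_D$ defines a marked model satisfying \textbf{(R)}. By Proposition~\ref{BM splits} and Corollary~\ref{PAC approx}, $\xi$ extends to a section.
\end{proof}

We now transfer this to finite fields. To avoid assuming resolution of singularities in positive characteristic, we work with arbitrary equations.

\begin{definition}
A \emph{presentation of complexity at most $N$} of $X$ consists of an embedding $B\subseteq\Pp^N_k$ and a closed subscheme $\cY\subseteq B\times\Pp^N$ with generic fibre $X$, such that $B\subseteq\Pp^N$ and $\cY\subseteq\Pp^N\times\Pp^N$ are cut out by forms of total degree at most $N$. The \emph{height} of $y\in X(K)$ is the degree of the pull-back of $\cO(1)$ under the map $B\to\Pp^N$ that it defines. As before, $x\in X(\Aa_K)$ has restrictions $x|_D:D\to\cY$.
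\end{definition}

\begin{theorem}\label{global}
For every $N$, there is a constant $C(N)$ with the following property. Let $k$ be a finite field of characteristic at least $C(N)$, and let $X$ be a smooth projective separably rationally connected variety over $K=k(B)$, with a presentation of complexity at most $N$. Then, for every $x\in X(\Aa_K)^{\Br}$ and every effective divisor $D$ of degree at most $N$, there is a $y\in X(K)$ of height at most $C(N)$ with $y|_D=x|_D$.

In particular, $X(K)\neq\emptyset$ if and only if $X(\Aa_K)^{\Br}\neq\emptyset$.
\end{theorem}

\begin{proof}
Otherwise, for every $i\geq1$, there is a counterexample $(k_i,B_i,\cY_i,D_i,x_i)$ for the constant $i$; let $X_i$ be the generic fibre of $\cY_i$. Let $k$ be a non-principal ultraproduct of the $k_i$. It is pseudo-finite of characteristic zero. The degrees being bounded, the $B_i$, $\cY_i$ and $D_i$ define $B$, $\cY$ and $D$ over $k$.

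Any finite amount of algebraic data over $k$ is defined over a finitely generated subring $\Lambda$, and the inclusion $\Lambda\subseteq k$ is induced by homomorphisms $\Lambda\to k_i$, for almost all $i$. We will enlarge $\Lambda$ finitely many times, and specialize along these homomorphisms. By constructibility, $B$ is a smooth geometrically connected curve and the generic fibre $X$ of $\cY$ is smooth and geometrically integral. Moreover, $X$ and almost all $X_i$ are fibres of one smooth projective family over an integral scheme, $X$ being the generic fibre. By Fact~\ref{RC}.(2), $X$ is rationally connected.

Resolving the closure of $X$ in $\cY$, we find a model $\cX$ with a morphism to $\cY$. Choose a non-zero divisor $D'\geq D$ such that $\cX$ is smooth over the complement of its support and \textbf{(R)} holds. For almost all $i$, these specialize to a model $\cX_i\to\cY_i$ of $X_i$ and a divisor $D_i'\geq D_i$, and the restriction $\xi_i:D_i'\to\cX_i$ of $x_i$ defines a marked model. The $\xi_i$ are $k_i$-points of one $\Lambda$-scheme of finite type. So they define a marking $\xi:D'\to\cX$, of which they are specializations.

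Fix $m$. By the finiteness and generic base change theorem \cite[Th\'eor\`eme~1.9]{Del}, after inverting an element of $\Lambda$, there is an exact sequence of finite \'etale group schemes over $\Lambda$ whose fibres over $k$ and over the $k_i$ are the corresponding sequences $(\mathrm E_m)$. Its retractions form a finite \'etale $\Lambda$-scheme. By Proposition~\ref{BM splits}, this scheme has a $k_i$-point for almost all $i$. By \L o\'s's theorem, it has a $k$-point.

So every $(\mathrm E_m)$ splits over $k$ and, by Corollary~\ref{PAC approx}, $\xi$ extends to a section of $\cX\to B$. For almost all $i$, this section specializes to a section of $\cX_i$ extending $\xi_i$, whose height does not depend on $i$. For large $i$, this contradicts the choice of the counterexample.
\end{proof}

\begin{corollary}\label{Fano global}
For every $n$ and $h$, there is a constant $C$ such that the following holds whenever $\Ff_q$ has characteristic at least $C$. Let $X\subseteq\Pp^n_{\Ff_q(t)}$ be a smooth complete intersection of dimension at least three, defined by forms of degrees $d_1,\ldots,d_r$, with $\sum_i d_i\leq n$, whose coefficients are polynomials of degree at most $h$. If $X$ has a point in every completion of $\Ff_q(t)$, then it has a rational point, of height at most $C$.
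\end{corollary}

\begin{proof}
We argue as in Theorem~\ref{global}. The variety $X$ over the ultraproduct is a smooth Fano complete intersection. The marking $\xi$ takes values in the smooth locus, so the proof of Corollary~\ref{Fano PAC} shows directly that it extends to a section, once $D'$ is large enough.
\end{proof}

\begin{remark}
Theorem~\ref{global} applies, for instance, to all del Pezzo surfaces and all conic bundles over $\Pp^1_K$. The proof gives no explicit value for $C(N)$. Since the constant also depends on the degree of $D$, we obtain density over pseudo-finite fields of constants, but only approximation to a bounded order over each finite field.
\end{remark}

\end{document}
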